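\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\U}{{\rm U}}
\newcommand{\As}{{\rm As}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\rprod}{\sideset{}{^*}\prod}

\begin{document}

\title{The Plancherel formula for symplectic models of unitary groups}
\author{Claude}
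\date{Autonomous unpublished manuscript}

\begin{abstract}
Dijols and Prasad proved that cuspidal representations of the quasi-split unitary group $\U_{2n}$ have no symplectic period, locally or globally. We strengthen the local theorem to an explicit Plancherel formula for $\Sp_{2n}(F)\backslash \U_{2n}(F)$, valid for every $n$ and every quadratic extension $E/F$ of local fields of characteristic zero. The spectrum consists of Langlands quotients indexed by the tempered $L$-packets of $\U_n$, and the Plancherel measure is exactly that of $\GL_n(F)\backslash\GL_n(E)$. This also gives the relative discrete series and their formal degrees. Over a number field, we express the symplectic period of the corresponding residual automorphic representations as an Euler product of the same local linear forms, with an exact constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

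A reductive group $G$ with a symmetric subgroup $H$ gives rise to two parallel problems. Over a local field, one wants to decompose $L^2(H\backslash G)$. Over a number field $k$, one wants to evaluate the period
$$\Per(\varphi)=\int_{H(k)\backslash H(\A)}\varphi(h)\,dh$$
of an automorphic form $\varphi$ on $G$. According to the conjectures of Sakellaridis and Venkatesh [SV], the solution of the first problem supplies the Euler factors for the second. For $(\GL_{2n},\Sp_{2n})$ the subject began with the vanishing theorems of Heumos--Rallis [HR] and Jacquet--Rallis [JR] for cuspidal representations. The $p$-adic Plancherel formula was found much later by Lapid and Offen [LO].

This paper is about the pair $(\U_{2n},\Sp_{2n})$, where $\U_{2n}$ is the quasi-split unitary group of a quadratic extension. Dijols and Prasad [DP] proved that no cuspidal representation of a $p$-adic $\U_{2n}$ is distinguished by $\Sp_{2n}$, and that $\Per$ vanishes on cusp forms. The local statement was proved independently by Mitra and Offen [MO1], who extended it in [MO2] to many tempered representations. Distinguished representations were constructed locally by Morimoto [Mo], and globally, as residues of Eisenstein series on the Siegel parabolic, by Pollack, Wan and Zydor [PWZ]. Wang and Xin [WX] restricted the cuspidal data which can contribute to $\Per$, and Li and Liu [LL] have established the geometric side of a comparison of relative trace formulas. The $L^2$-spectrum for $n=2$ is accessible by theta correspondence, cf.\ [GG]. Over $\R$ there is the general Plancherel theorem of [De] and [BS], which is formulated in terms of relative discrete series and not of Langlands parameters.

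We determine here the whole of the local $L^2$-spectrum. Let $E/F$ be a quadratic extension of local fields of characteristic zero. Let $\T$ be the set of irreducible tempered representations of $\GL_n(E)$ with conjugate-orthogonal parameter, and let $\mu$ be the Plancherel measure of $\GL_n(F)\backslash\GL_n(E)$. This is a measure on $\T$, computed by Beuzart-Plessis [BP] in terms of adjoint $\gamma$-factors. For $\tau\in\T$ let $\pi_\tau$ be the Langlands quotient of the representation of $\U_{2n}(F)$ induced from $\tau|\det|_E^{1/2}$. We prove in Theorem \ref{local} that
$$L^2(\Sp_{2n}(F)\backslash \U_{2n}(F))\ \cong\ \int_{\T}^{\oplus}\pi_\tau\,d\mu(\tau).$$
The isomorphism is explicit. It is given by an inner product $[\,,]$ on $\pi_\tau$ and an $\Sp_{2n}(F)$-invariant linear form $\lambda$ on $\pi_\tau$, both defined by convergent integrals. No $\pi_\tau$ is cuspidal, or even tempered, so the local theorem of [DP] in characteristic zero is a consequence.

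For the global result, let $K/k$ be a quadratic extension of number fields. Let $\tau$ be the isobaric sum of $r$ distinct distinguished cuspidal representations of general linear groups over $K$, of total degree $n$. Then $\otimes_v\pi_{\tau_v}$ occurs in the residual spectrum of $\U_{2n}$. We prove in Theorem \ref{global} that its factorizable vectors satisfy
$$\frac{|\Per(\varphi)|^2}{\langle\varphi,\varphi\rangle}=\frac1{2^r}\ \rprod_v\frac{|\lambda_v(\varphi_v)|^2}{[\varphi_v,\varphi_v]_v},$$
the product being regularized by $L$-functions. These two theorems are what [SV] predicts for this pair.

Both rest on two identities, Propositions \ref{inversion} and \ref{exchange}, which are proved by Fourier inversion along the Klingen mirabolic subgroups of [DP]. The first shows that a function on the symmetric space can be recovered from one degenerate Whittaker coefficient. Deducing a Plancherel formula from an inversion of this kind is the strategy of [LO] and [BP]. The second computes the effect of the intertwining operator on this coefficient. What we need about $\GL_n$ is quoted, chiefly from [BP] and [BCZ].

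We do not classify the distinguished representations which are absent from $L^2$, and the global theorem concerns only the residual representations described above.

\section{Notation}

Until Section \ref{sec:global}, $F$ is a local field of characteristic zero, and $E=F\oplus\iota F$ is a quadratic \'etale algebra with $\bar\iota=-\iota$. We allow $E=F\times F$ in Sections \ref{sec:fourier} and \ref{sec:forms} for the sake of the global application. Put $|x|_E=|x\bar x|$ and $\nu=|\det|_E$. Fix a non-trivial character $\psi$ of $F$, and put $\psi_E(a+\iota b)=\psi(b)$.

Let $W$ be the symplectic space over $F$ with basis $e_1,\dots,e_n,f_1,\dots,f_n$, where $\langle e_i,f_j\rangle=\delta_{ij}$ and both the $e_i$ and the $f_i$ span Lagrangians. Let $L$ be the span of the $e_i$. Extend the form to a skew-hermitian form on $W_E=W\otimes E$, conjugate-linear in the first variable, and put
$$G=\U(W_E),\qquad H=\Sp(W),\qquad X=H\backslash G.$$
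For a subgroup $J$ of $G$ we write $J_H=J\cap H$. The Klingen mirabolic subgroup $Q$ is the stabilizer of $e_1$ in $H$.

Let $P=MN$ be the stabilizer of $L\otimes E$. For $a\in\GL_n(E)$, the element $m(a)\in M$ acts by $a$ on the $e_i$ and by ${}^t\bar a^{-1}$ on the $f_i$. The group $N$ is that of hermitian matrices. Let $Z_n\subset\GL_n$ be the upper triangular unipotent group, and let $B=TU$ be the Borel subgroup with $T$ diagonal and $U=m(Z_n(E))N$. Define a character of $U$, trivial on $N$ and on $U_H$, by
$$\psi_U(m(u))=\psi_E(u_{12}+\dots+u_{n-1,n}).$$
For $t=m({\rm diag}(t_1,\dots,t_n))\in T_H$ the modulus characters are
\begin{equation}\label{modulus}
\delta_B^{1/2}(t)=\prod_i|t_i|^{2(n-i)+1},\qquad \delta_{B_H}(t)=\delta_B^{1/2}(t)\,\nu^{1/2}(t).
\end{equation}
For $t\in T$ and $R>0$ put $\omega_R(t)=\prod_{i<n}(1+|t_i/t_{i+1}|_E)^{-R}$. The letter $\kappa$ denotes an element of a fixed good maximal compact subgroup.

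Define $w\in H$ by
$$wf_{n+1-i}=e_i,\qquad we_{n+1-i}=-f_i.$$
Then $w^2=-1$. Conjugation by $w$ preserves $m(Z_n(E))$. It also preserves the restriction of $\psi_U$ to this group, because $\psi_E(-\bar x)=\psi_E(x)$.

The measure on $F$ is self-dual for $\psi$, and that on $E=F\oplus\iota F$ is the product measure. Vector spaces and unipotent groups get the product measure in their standard coordinates, and $\GL_j$ gets $|\det a|^{-j}\prod da_{pq}$. On the open cells $NMwN$ of $G$ and $N_HM_HwN_H$ of $H$, the Haar measures are respectively
$$\nu(a)^{-n}\,dn_1\,da\,dn_2\qquad\text{and}\qquad|\det a|^{-n-1}\,dn_1\,da\,dn_2 .$$
The second comes from an invariant differential form which is a generator over $\Z$. Hence, for the analogous measure on $Q$, the quotient measure on $Q\backslash H\cong W-\{0\}$ is that of $W$. All quotients carry quotient measures. The right translate of a function $\phi$ by $g$ is written $g\phi$.

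\section{Fourier inversion along the Klingen mirabolic}\label{sec:fourier}

The vanishing theorem of [DP] comes from expanding a representation along a chain of Klingen mirabolic subgroups. In this section the expansion is carried out for functions, where it gives exact identities.

The space suited to induction on $n$ is the vector bundle $\widetilde X=H\backslash(G\times W)$ over $X$. A function on it is a function with $\Phi(hg,hx)=\Phi(g,x)$ for $h\in H$. For $\Phi$ in the Schwartz space $\Sc(\widetilde X)$, put
\begin{align*}
A\Phi(g)&=\int_{U_H\backslash U}\Phi(ug,e_1)\,\psi_U(u)^{-1}\,du,\\
A^*\Phi(g)&=\int_{U_H\backslash U}\int_L\Phi(ug,f_n+l)\,\psi_U(u)^{-1}\,dl\,du .
\end{align*}
Since $f_n+L$ is the $U_H$-orbit of $f_n$, each is an integral over an orbit of a unipotent group in an affine variety. Such orbits are closed, so both integrals converge absolutely.

\begin{lemma}\label{bound}
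Fix a matrix norm. For $\Phi\in\Sc(\widetilde X)$, $t\in T$ and every $R>0$,
$$|A\Phi(t\kappa)|\ll\delta_B^{1/2}(t)\,\nu^{-1/2}(t)\,\omega_R(t)\,(1+|t_1|_E^{-1})^{-R}\,\|t\bar t^{-1}\|^{-R}.$$
\end{lemma}

\begin{proof}
For $t\in T_H$, the substitution $u\mapsto tut^{-1}$ gives
$$A\Phi(tg)=\frac{\delta_B(t)}{\delta_{B_H}(t)}\int_{U_H\backslash U}\Phi(ug,t_1^{-1}e_1)\,\psi_U(tut^{-1})^{-1}\,du.$$
The integral is a partial Fourier transform of a Schwartz function, evaluated at $t_1^{-1}$ and the $t_i/t_{i+1}$. By \eqref{modulus} this proves the bound for $t\in T_H$, uniformly for $g$ in a compact set. If $E$ is a field, $T_H\backslash T$ is compact and we are done. If $E$ is split, take $g=s\kappa$ with $s$ in a complement of $T_H$ in $T$. Since $B_H\backslash B$ is closed in $X$, the integral also decreases rapidly in $s$.
\end{proof}

We now set up the induction. Let $W'$ be the span of the $e_i,f_i$ with $i\geq2$, and mark by a prime the objects attached to $W'$. The stabilizer of $e_1$ in $G$ is $V\rtimes G'$, with $V$ a Heisenberg group, and $Q=V_H\rtimes H'$. For $\eta\in W'$ define $v(\eta)\in V$ by
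$$f_1\mapsto f_1+\iota\eta,\qquad y\mapsto y+\langle\iota\eta,y\rangle e_1\quad(y\in W'_E).$$
These elements represent $V_H\backslash V$. They satisfy $hv(\eta)h^{-1}=v(h\eta)$ for $h\in H'$, and $\psi_U(v(\eta))^{-1}=\psi(\langle\eta,e_2\rangle)$. For $g\in G$ put
$$\Phi_g(g',y)=\int_{W'}\Phi(v(\eta)g'g,e_1)\,\psi(\langle\eta,y\rangle)\,d\eta\qquad(g'\in G',\ y\in W').$$

The map $(g',\eta)\mapsto(v(\eta)g',e_1)$ identifies $\widetilde X'$ with a closed submanifold of $\widetilde X$, namely the fiber over $e_1$ of $(g,x)\mapsto g^{-1}x$. The function $\Phi_g$ is obtained by restricting $g\Phi$ to this submanifold and taking the fiberwise Fourier transform. Hence $\Phi_g\in\Sc(\widetilde X')$. Since $U=V\rtimes U'$,
\begin{equation}\label{step}
A\Phi(g'g)=A'\Phi_g(g')\qquad(g'\in G').
\end{equation}

\begin{proposition}\label{inversion}
For $\Phi\in\Sc(\widetilde X)$ we have, with absolute convergence,
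$$\Phi(g,e_1)=\int_{U_H\backslash Q}A\Phi(qg)\,dq.$$
\end{proposition}

\begin{proof}
We have $U_H\backslash Q=U'_H\backslash H'$. By Lemma \ref{bound} for $g\Phi$, formula \eqref{modulus} and the Iwasawa decomposition, the integral is dominated by
\begin{equation}\label{torus}
\int_{T'_H}\omega_R(t)\prod_{i\geq2}|t_i|_E^{-1}\,dt.
\end{equation}
Here $t_1=1$, so $\omega_R(t)$ decreases rapidly when any $|t_i|$ tends to $0$, and \eqref{torus} is finite for large $R$.

For $n=1$ there is nothing to prove. For $n>1$, Fourier inversion on $W'$ and the induction hypothesis give
$$\Phi(g,e_1)=\int_{W'}\Phi_g(1,y)\,dy=\int_{Q'\backslash H'}\Phi_g(h,e_2)\,dh=\int_{U'_H\backslash H'}A'\Phi_g(h)\,dh.$$
Now apply \eqref{step}.
\end{proof}

\begin{proposition}\label{exchange}
For $\Phi\in\Sc(\widetilde X)$ we have, with absolute convergence,
$$\int_NA\Phi(wng)\,dn=A^*\Phi(g).$$
\end{proposition}

\begin{proof}
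By Lemma \ref{bound}, $|A\Phi(t\kappa)|\ll\delta_B^{1/2}(t)\nu(t)$. The right side defines a spherical vector in a principal series, whose intertwining integral over $N$ converges. This proves convergence.

For $n=1$ both sides equal $\int_N\Phi(g,n^{-1}f_1)\,dn$. Let $n>1$. Write $w=w'\sigma$, where $\sigma\in H$ is given by
$$\sigma e_i=e_{i+1},\quad\sigma f_i=f_{i+1}\quad(i<n),\qquad\sigma f_n=e_1,\quad\sigma e_n=-f_1.$$
Then $N=\sigma^{-1}N'\sigma\times N_1$, where $N_1$ consists of the hermitian matrices supported on the last row and column. By \eqref{step} and the induction hypothesis, the left side is $\int_{N_1}A'^*\Phi_{\sigma n_1g}(1)\,dn_1$, that is,
$$\int_{N_1}\int_{U'_H\backslash U'}\left[\int_{L'}\int_{W'}\Phi(v(\eta)u'\sigma n_1g,e_1)\,\psi(\langle\eta,f_n+l\rangle)\,d\eta\,dl\right]\psi_U(u')^{-1}du'\,dn_1.$$
Since $L'$ is a Lagrangian of $W'$, Fourier inversion turns the bracket into
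$$\int_{L'}\Phi(v(\eta)u'\sigma n_1g,e_1)\,\psi(\eta_n)\,d\eta,\qquad\eta=\eta_2e_2+\dots+\eta_ne_n.$$

For $\eta\in L'$, the element $c(\eta)=\sigma^{-1}v(\eta)\sigma$ lies in $M$. It fixes $e_1,\dots,e_{n-1}$, and
$$c(\eta)e_n=e_n-\iota(\eta_2e_1+\dots+\eta_ne_{n-1}).$$
Thus $\psi(\eta_n)=\psi_U(c(\eta))^{-1}$. Moving $\sigma\in H$ to the second argument of $\Phi$, we arrive at
$$\int\Phi(ug,f_n)\,\psi_U(u)^{-1}\,d\eta\,du'\,dn_1,\qquad u=c(\eta)\cdot\sigma^{-1}u'\sigma\cdot n_1.$$

The stabilizer $S$ of $f_n$ in $U$ is the semi-direct product of the last column of $m(Z_n(E))$ with $\sigma^{-1}U'\sigma$, and multiplication $S\times N_1\to U$ is bijective. So $u$ runs once through $S_H\backslash U$, with its standard measure. As $S_H\backslash U_H\cong f_n+L$, the integral is $A^*\Phi(g)$.
\end{proof}

\section{Two invariant linear forms}\label{sec:forms}

The aim of this section is to construct the inner product and the invariant linear form which occur in our theorems. The global application requires more than tempered representations. So let $\tau$ be any irreducible unitary generic representation of $\GL_n(E)$ which is distinguished by $\GL_n(F)$, and let $\Wh(\tau)$ be its Whittaker model for $\psi_U$. We use the following known facts.

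First, $\tau\cong\bar\tau^\vee$, cf.\ [Fl], [AG]. Second, with $\GL_{n-1}$ embedded in the upper left corner, the integrals
$$\langle W_1,W_2\rangle=\int_{Z_{n-1}(E)\backslash\GL_{n-1}(E)}W_1\overline{W_2},\qquad\beta(W_1)=\int_{Z_{n-1}(F)\backslash\GL_{n-1}(F)}W_1$$
converge and are not identically zero on $\Wh(\tau)$. They are invariant under $\GL_n(E)$ and $\GL_n(F)$ respectively, cf.\ [Be], [Ba], [Ok], [Ke]. Third, $\tau$ is induced from essentially square-integrable representations with exponents in $(-\frac12,\frac12)$. By the asymptotics of Whittaker functions, every $W_1\in\Wh(\tau)$ therefore satisfies
\begin{equation}\label{gauge}
|W_1(t\kappa)|\leq C\,\delta_{B\cap M}^{1/2}(t)\,\chi(t)\,\omega_R(t),\qquad\chi(t)=\prod_i|t_i|_E^{b_i},\quad|b_i|<\tfrac12,
\end{equation}
for all $R$, with real $b_i$ depending only on $\tau$. (If $E$ is split, each of the two factors has its own exponents $b_i$.)

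Let $I(\tau,s)$ be the representation of $G$ obtained by normalized induction from $\tau\nu^s$. We realize it on functions $\phi$ on $N\backslash G$ such that
$$\phi(m(a)g)=\nu(a)^{n/2+s}\,\phi_g(a),\qquad\phi_g\in\Wh(\tau).$$
There is an invariant sesquilinear duality between $I(\tau,\frac12)$ and $I(\tau,-\frac12)$,
$$(\phi,\phi')=\int_{P\backslash G}\langle\phi_g,\phi'_g\rangle\,dg.$$

For $\phi\in I(\tau,\frac12)$ put
$$\M\phi(g)=\int_N\phi(wng)\,dn.$$
By \eqref{gauge}, $\phi$ is dominated by the spherical vector of the principal series induced from $\nu^{1/2}\chi$, and all exponents of this character are positive. The Gindikin--Karpelevich formula then gives
\begin{equation}\label{GK}
\int_N|\phi(wnt\kappa)|\,dn\ll\delta_B^{1/2}(t)\,\nu^{-1/2}(t)\,\chi(wtw^{-1}).
\end{equation}
Since $\tau\cong\bar\tau^\vee$, the map $\M$ is the standard intertwining operator $I(\tau,\frac12)\to I(\tau,-\frac12)$. Its source is a standard module, and its image $\pi_\tau$ is the Langlands quotient.

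By duality $I(\tau,-\frac12)$ has a unique irreducible subrepresentation. Hence
\begin{equation}\label{perp}
\pi_\tau=(\ker\M)^\perp .
\end{equation}
We can therefore define a non-degenerate invariant sesquilinear form on $\pi_\tau$ by
$$[\M\phi,\phi']=(\phi,\phi').$$

The two linear forms of the title are
\begin{align*}
\ell(\phi)&=\int_{P_H\backslash H}\beta(\phi_h)\,dh,&&\phi\in I(\tau,\tfrac12),\\
\lambda(\phi')&=\int_{U_H\backslash Q}\phi'(q)\,dq,&&\phi'\in I(\tau,-\tfrac12).
\end{align*}
The first makes sense because $\nu^{(n+1)/2}=\delta_{P_H}$ on $M_H$. It is $H$-invariant, and it is nonzero because $P_H\backslash H$ is closed in $P\backslash G$. The second is dominated by the integral \eqref{torus} with $\chi$ inserted, so it converges absolutely and is continuous. A priori it is invariant only under $Q$.

\begin{proposition}\label{transition}
We have $\lambda\circ\M=\ell$. In particular $\lambda$ is a nonzero $H$-invariant linear form on $\pi_\tau$.
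\end{proposition}

\begin{proof}
The complement of the zero section of $\widetilde X$ is $Q\backslash G$. Take $\Phi\in C_c^\infty(Q\backslash G)$ and $\phi\in I(\tau,\frac12)$, and consider
$$J=\int_{m(Z_n(E))\backslash G}\phi(wg)\,\overline{A\Phi(g)}\,dg.$$
By Lemma \ref{bound} and \eqref{GK}, this is dominated by
$$\int_T\nu^{-1}(t)\,\chi(wtw^{-1})\,\omega_R(t)\,(1+|t_1|_E^{-1})^{-R}\,\|t\bar t^{-1}\|^{-R}\,dt,$$
which is finite. Integrating first over $N$, and then unfolding $A\Phi$, we get
\begin{equation}\label{first}
J=\int_{U\backslash G}\M\phi(g)\,\overline{A\Phi(g)}\,dg=\int_{Q\backslash G}\lambda(g\M\phi)\,\overline{\Phi(g,e_1)}\,dg.
\end{equation}

We compute $J$ again after replacing $g$ by $wg$. The element $w^2=-1$ acts trivially on $\phi$, since $\tau$ is distinguished. So Proposition \ref{exchange} gives
$$J=\int_{U\backslash G}\phi(g)\,\overline{A^*\Phi(g)}\,dg=\int_{U_H\backslash G}\phi(g)\int_L\overline{\Phi(g,f_n+l)}\,dl\,dg.$$
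For $x\in F^n$ put $\Psi_g(x)=\int_L\overline{\Phi(g,\sum x_jf_j+l)}\,dl$. Replace $g$ by $m(a)hg$, where $a\in Z_n(F)\backslash\GL_n(F)$, $h\in P_H\backslash H$ and $g\in X$. This gives
$$J=\int_X\int_{P_H\backslash H}\int_{Z_n(F)\backslash\GL_n(F)}\phi_{hg}(a)\,\Psi_{hg}(a_{n1},\dots,a_{nn})\,|\det a|\,da\,dh\,dg.$$
The two outer integrals are over compact sets, and the inner one converges absolutely by \eqref{gauge}. This justifies the unfolding.

Now integrate first over those $a$ which have a given last row. By the $\GL_n(F)$-invariance of $\beta$, the inner integral equals
$$\beta(\phi_{hg})\int_{F^n}\Psi_{hg}(x)\,dx=\beta(\phi_{hg})\int_W\overline{\Phi(g,x)}\,dx.$$
Consequently
$$J=\int_X\ell(g\phi)\int_W\overline{\Phi(g,x)}\,dx\,dg=\int_{Q\backslash G}\ell(g\phi)\,\overline{\Phi(g,e_1)}\,dg.$$
Since $\Phi$ is arbitrary, comparison with \eqref{first} proves the proposition.
\end{proof}

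\begin{remark}
Identities of this type are the model transitions of Lapid and Mao [LM1]. For the present pair, with $F$ $p$-adic and $n$ even, such a transition is due to Morimoto [Mo]. The proof above is independent of theirs, and covers all $n$ and all local fields of characteristic zero.
\end{remark}

\section{The Plancherel formula}

In this section $E$ is a field. We first recall the result of [BP] for $Y=\GL_n(F)\backslash\GL_n(E)$. The representations in $\T$ are distinguished, so Section \ref{sec:forms} applies to them. For $\xi\in C_c^\infty(Y)$ and $\tau\in\T$, define $\xi_\tau\in\Wh(\tau)$ by
$$\langle W_1,\xi_\tau\rangle=\int_Y\beta(aW_1)\,\overline{\xi(a)}\,da\qquad(W_1\in\Wh(\tau)).$$

\begin{theorem}[Beuzart-Plessis]\label{BP}
There is a Radon measure $\mu$ with support $\T$ such that, for all $\xi\in C_c^\infty(Y)$,
\begin{align}
\int_Y|\xi(a)|^2\,da&=\int_\T\langle\xi_\tau,\xi_\tau\rangle\,d\mu(\tau),\notag\\
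\int_{Z_n(F)\backslash Z_n(E)}\xi(ua)\,\psi_U(m(u))^{-1}\,du&=\int_\T\xi_\tau(a)\,d\mu(\tau).\label{whitt}
\end{align}
The map $\tau\mapsto\xi_\tau$ is continuous. The functions $\xi_\tau$ satisfy \eqref{gauge} with $\chi$ independent of $\tau$, and with $C$ a locally bounded, $\mu$-integrable function of $\tau$, uniformly for $\xi$ in a bounded set.
\end{theorem}

The last assertion holds because $\tau\mapsto\xi_\tau$ is a Schwartz function with values in the tempered Whittaker functions, and $\mu$ has moderate growth. The Haar measures of [BP] differ from ours by constants. With ours the same $\mu$ occurs in the two formulas. Indeed, the first is obtained by applying $\beta$ to the second, and $\beta$ of the left side of \eqref{whitt} is exactly $\xi(1)$, by Fourier inversion for self-dual measures. The explicit form of $\mu$ is recalled in Section \ref{sec:param}.

For $\varphi\in C_c^\infty(X)$ and $\tau\in\T$, define $\varphi_\tau\in I(\tau,-\frac12)$ by
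$$(\phi,\varphi_\tau)=\int_X\ell(g\phi)\,\overline{\varphi(g)}\,dg\qquad(\phi\in I(\tau,\tfrac12)).$$
By Proposition \ref{transition}, $\ell$ vanishes on $\ker\M$. So $\varphi_\tau\in\pi_\tau$ by \eqref{perp}. The map $\varphi\mapsto\varphi_\tau$ is equivariant and nonzero, hence has dense image in $\pi_\tau$.

\begin{proposition}\label{pointwise}
For $\varphi\in C_c^\infty(X)$ and $g\in G$,
$$\varphi(g)=\int_\T\lambda(g\varphi_\tau)\,d\mu(\tau).$$
The integrand is continuous in $\tau$, and the integral converges absolutely, locally uniformly in $g$.
\end{proposition}

\begin{proof}
Consider the Radon transform
$$R_g\varphi(a)=\nu(a)^{(1-n)/2}\int_{N_H\backslash N}\varphi(n\,m(a)g)\,dn.$$
The space $N_H\backslash N$ is that of alternating matrices over $F$, on which $a\in\GL_n(F)$ acts with modulus $|\det a|^{n-1}$. Also $P_H\backslash P$ is closed in $X$. Hence $R_g\varphi\in C_c^\infty(Y)$. Integration in stages gives
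$$(\phi,\varphi_\tau)=\int_{P_H\backslash G}\beta(\phi_g)\,\overline{\varphi(g)}\,dg=\int_{P\backslash G}\int_Y\beta(a\phi_g)\,\overline{R_g\varphi(a)}\,da\,dg,$$
which says that $(\varphi_\tau)_g=(R_g\varphi)_\tau$. Formula \eqref{whitt} for $\xi=R_g\varphi$ and $a=1$ now reads
\begin{equation}\label{expansion}
\int_{U_H\backslash U}\varphi(ug)\,\psi_U(u)^{-1}\,du=\int_\T\varphi_\tau(g)\,d\mu(\tau).
\end{equation}

Choose $b\in C_c^\infty(W_E)$ with $b(e_1)=1$, and put $\Phi(g,x)=\varphi(g)b(g^{-1}x)$. For $g\in Q$ the left side of \eqref{expansion} is $A\Phi(g)$. By Proposition \ref{inversion} its integral over $U_H\backslash Q$ is $\varphi(1)$.

On the right side, Theorem \ref{BP} applied to the functions $R_\kappa\varphi$ gives
$$|\varphi_\tau(t\kappa)|\leq C(\tau)\,\delta_B^{1/2}(t)\,\nu^{-1/2}(t)\,\chi(t)\,\omega_R(t).$$
This majorant is integrable on $(U_H\backslash Q)\times\T$. Fubini's theorem yields the formula for $g=1$, and dominated convergence yields the continuity. The general case follows by translating $\varphi$.
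\end{proof}

\begin{theorem}\label{local}
Let $E/F$ be a quadratic extension of local fields of characteristic zero. For every $\tau\in\T$ the form $[\,,]$ is a positive definite inner product on $\pi_\tau$, and the representations $\pi_\tau$ are pairwise inequivalent. For $\varphi,\varphi'\in C_c^\infty(X)$,
\begin{equation}\label{planch}
\int_X\varphi(g)\,\overline{\varphi'(g)}\,dg=\int_\T[\varphi_\tau,\varphi'_\tau]\,d\mu(\tau).
\end{equation}
The map $\varphi\mapsto(\varphi_\tau)_\tau$ extends to an isomorphism of unitary representations
$$L^2(\Sp_{2n}(F)\backslash\U_{2n}(F))\ \cong\ \int_\T^\oplus\pi_\tau\,d\mu(\tau).$$
\end{theorem}

\begin{proof}
Write $\varphi_\tau=\M\phi$. By Proposition \ref{transition},
$$\int_X\lambda(g\varphi_\tau)\,\overline{\varphi'(g)}\,dg=\int_X\ell(g\phi)\,\overline{\varphi'(g)}\,dg=(\phi,\varphi'_\tau)=[\varphi_\tau,\varphi'_\tau].$$
So \eqref{planch} follows from Proposition \ref{pointwise}, and its integrand is continuous and integrable.

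Next we check that $\tau$ is determined by the cuspidal support of $\pi_\tau$ if $F$ is $p$-adic, and by its infinitesimal character if $F=\R$. In the first case these data give the cuspidal support of $\tau\nu^{1/2}\times\tau\nu^{-1/2}$, hence that of $\tau$, and a generic representation is determined by its cuspidal support. In the second case $\tau$ is induced from unitary characters $z^{p_i}\bar z^{-\bar p_i}$. The infinitesimal character of $\pi_\tau$ is the multiset $\{p_i\pm\frac12\}$, which determines the $p_i$.

Now let $f\in C_c^\infty(G)$ be finite on both sides under the maximal compact subgroup, and let $\varphi$ be the result of applying $f$ to an element of $C_c^\infty(X)$. Then $\varphi_\tau$ vanishes outside a finite union $\T_f$ of connected components of $\T$. Let $z$ be an element of the Bernstein center if $F$ is $p$-adic, or a smooth multiplier in the sense of Arthur [A2] if $F=\R$. Applying $z$ to $f$ produces a function in $C_c^\infty(X)$ whose transform is $z(\tau)\varphi_\tau$, where $z(\tau)$ is the scalar attached to $z$ and $\pi_\tau$.

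The functions $z(\tau)$ form an algebra of continuous functions on $\T_f$ which vanish at infinity and have no common zero. They separate points, by the second paragraph of this proof. The algebra is stable under complex conjugation, because each $\pi_\tau$ has a non-degenerate invariant sesquilinear form. By the Stone--Weierstrass theorem it is dense in $C_0(\T_f)$.

Formula \eqref{planch} gives
$$\int_\T|z(\tau)|^2\,[\varphi_\tau,\varphi_\tau]\,d\mu(\tau)\geq0$$
for all $z$. Since $\mu$ has full support, density and continuity give $[\varphi_\tau,\varphi_\tau]\geq0$ for every $\tau$. The vectors $\varphi_\tau$ so obtained are dense in $\pi_\tau$. Hence the non-degenerate form $[\,,]$ is hermitian and positive definite.

We thus have an equivariant isometry of $L^2(X)$ into the direct integral. A section $(v_\tau)$ orthogonal to its image satisfies $\int z(\tau)[\varphi_\tau,v_\tau]\,d\mu(\tau)=0$ for all $z$ and $\varphi$ as above. So $[\varphi_\tau,v_\tau]=0$ almost everywhere. Letting $\varphi$ run through a countable dense family shows that $v_\tau=0$ almost everywhere.
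\end{proof}

\begin{corollary}\label{discrete}
The irreducible subrepresentations of $L^2(X)$ are the $\pi_\tau$ with $\tau=\delta_1\times\dots\times\delta_r$, where the $\delta_i$ are pairwise distinct square-integrable representations with conjugate-orthogonal parameters. Each occurs once, and for $v\in\pi_\tau$,
$$\int_X|\lambda(gv)|^2\,dg=\frac{[v,v]}{\mu(\{\tau\})}.$$
\end{corollary}

\begin{proof}
These $\tau$ are the isolated points of $\T$, and by \eqref{density} below they are the atoms of $\mu$. The projection of $\varphi$ to $\pi_\tau$ is the function $g\mapsto\mu(\{\tau\})\lambda(g\varphi_\tau)$, and its squared norm is $\mu(\{\tau\})[\varphi_\tau,\varphi_\tau]$.
\end{proof}

\begin{remark}
If a cuspidal representation of the $p$-adic group $G$ were distinguished, its contragredient would be a quotient of $C_c^\infty(X)$, and hence a direct summand. No $\pi_\tau$ is cuspidal, so Corollary \ref{discrete} contains the local vanishing theorem of [DP] and [MO1] for $p$-adic fields.
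\end{remark}

\section{Periods of residual automorphic representations}\label{sec:global}

In this section we show that the forms $\lambda$ and $[\,,]$ are the Euler factors of the global period and of the Petersson norm.

Let $K=k\oplus\iota k$ be a quadratic extension of number fields, with quadratic character $\eta$. The groups $G,H,P,U$ are now defined over $k$, and $\psi$ is a non-trivial character of $k\backslash\A$. We write $[J]=J(k)\backslash J(\A)$, and use Tamagawa measures.

Suppose that for almost all $v$ the number $c_v$ is a product of local $L$-factors $L_{j,v}(s_j)^{\pm1}$. We define $\prod^*_vc_v$ by replacing each partial product $\prod_{v\notin S}L_{j,v}(s_j)$ with the leading Laurent coefficient of $L_j^S(s)$ at $s_j$. The Tamagawa measures are the products of our local measures in this sense. Pure tensors are always written with their local Whittaker functions equal to $1$ at the identity for almost all $v$.

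Let $\tau_1,\dots,\tau_r$ be pairwise distinct unitary cuspidal representations of the groups $\GL_{n_i}(\A_K)$, with $\sum n_i=n$, such that each Asai $L$-function $L(s,\tau_i,\As)$ has a pole at $s=1$. This means that $\tau_i$ is distinguished by $\GL_{n_i}(\A)$. Put $\tau=\tau_1\times\dots\times\tau_r$. Its local components satisfy the hypotheses of Section \ref{sec:forms}.

Let $P_1\subset P$ be the standard parabolic subgroup of type $(n_1,\dots,n_r)$. Let $\mathcal I$ be the representation of $G(\A)$ induced from $\otimes_i\tau_i\nu^{1/2}$. For $\phi\in\mathcal I$, let $E(\phi,s)$ be the Eisenstein series of the flat section through $\phi$ with exponents $s=(s_1,\dots,s_r)$. Put $s_0=(\frac12,\dots,\frac12)$ and
$$\E\phi=\lim_{s\to s_0}\ \prod_i(s_i-\tfrac12)\cdot E(\phi,s).$$
By [GRS, Theorem 2.1] and its proof, this limit exists, is not identically zero, and is square-integrable. Only the Weyl elements which change the signs of all the $s_i$ contribute to its constant terms, so its cuspidal exponents are all equal to $-s_0$.

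The image $\E_\tau$ of $\E$ is a unitary quotient of $\mathcal I\cong\otimes_vI(\tau_v,\frac12)$. It is therefore irreducible and isomorphic to $\otimes_v\pi_{\tau_v}$. By the functional equation it does not depend on the order of the $\tau_i$.

For $\phi\in\mathcal I$, let $W_\phi\in\otimes_vI(\tau_v,\frac12)$ be the Whittaker coefficient of the Eisenstein series on $M$ formed from $\phi$. For $\varphi\in\E_\tau$ put
$$W_\varphi(g)=\int_{[U]}\varphi(ug)\,\psi_U(u)^{-1}\,du.$$

We quote two facts about $\GL_n$ from [BCZ], where they are deduced from the Rankin--Selberg integrals of Jacquet--Shalika and of Flicker. For $x$ in the induced representation $\tau$, let $W_x$ be the Whittaker coefficient of its Eisenstein series.
\begin{enumerate}
\item[(a)] The inner product on $\tau$ induced from the Petersson products of the $\tau_i$ is $\prod^*_v\langle W_{x,v},W_{x',v}\rangle$.
\item[(b)] Suppose that a pseudo-Eisenstein series on $\GL_n(\A_K)$ with cuspidal datum $\otimes_i\tau_i$ is formed from a section whose Mellin transform at $0$ is $x$. Then its integral over $\GL_n(k)\backslash\GL_n(\A)$ is $2^{-r}\prod^*_v\beta(W_{x,v})$.
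\end{enumerate}
Mellin transforms are taken with the measure $\prod_id\log\nu(a_i)$ on the split center. The factor $2^{-r}$ reflects the equality $\nu=|\det|^2$ on $\GL_{n_i}(\A)$.

At an unramified place, let $\phi^0\in I(\tau_v,\frac12)$ and $W^0\in\pi_{\tau_v}$ be the normalized spherical vectors. The Gindikin--Karpelevich formula and the unramified Rankin--Selberg computations give
\begin{equation}\label{unram}
\begin{gathered}
\M\phi^0=\frac{L(1,\tau_v,\As)}{L(2,\tau_v,\As)}\,W^0,\qquad\ell(\phi^0)=\frac{L(1,\tau_v,\As)}{\prod_{i=1}^n\zeta_v(2i)},\\
(\phi^0,W^0)=\frac{L(1,\tau_v,\As)\,L(1,\tau_v,\As\otimes\eta)}{\prod_{i=1}^{2n}L(i,\eta_v^i)}.
\end{gathered}
\end{equation}

\begin{lemma}\label{coefficient}
For factorizable $\phi$ we have $W_{\E\phi}=2^{-r}\prod^*_v\M_vW_{\phi,v}$.
\end{lemma}

\begin{proof}
The only term of the constant term along $P$ which survives the residue is that of the open Bruhat cell. Its Whittaker coefficient is the product over $v$ of the integrals $\M_v$, taken with the parameter $s$. These converge near $s_0$. At an unramified place, $\M_v$ multiplies the normalized spherical vector by
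$$\prod_i\frac{L(2s_i,\tau_{i,v},\As)}{L(2s_i+1,\tau_{i,v},\As)}\ \prod_{i<j}\frac{L(s_i+s_j,\tau_{i,v}\times\bar\tau_{j,v})}{L(s_i+s_j+1,\tau_{i,v}\times\bar\tau_{j,v})}.$$
Since the $\tau_i$ are distinct, only the $r$ Asai numerators have a pole at $s_0$ globally. The residue of each in the variable $s_i$ is half its residue in the variable $2s_i$.
\end{proof}

For $\varphi\in\E_\tau$, let $\varphi_1$ be the $\otimes_i\tau_i\nu^{-1/2}$-component of its constant term along $P_1$. Let $(\phi,\varphi_1)$ be the natural pairing of $\varphi_1$ with $\phi\in\mathcal I$. The next lemma is a standard computation, of the kind made in [LM2].

\begin{lemma}\label{inner}
For factorizable $\phi\in\mathcal I$ and $\varphi\in\E_\tau$,
$$\langle\E\phi,\varphi\rangle=(\phi,\varphi_1)=\rprod_v(W_{\phi,v},W_{\varphi,v}).$$
\end{lemma}

\begin{proof}
Put $d(z)=(z_1-z_2)\cdots(z_{r-1}-z_r)z_r$. Let $\Lambda^{T}$ be Arthur's truncation operator, the letter $T$ denoting here the truncation parameter. Langlands' inner product formula [A1, \S4] gives
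$$\langle\Lambda^TE(\phi,s),\varphi\rangle=\sum_{\rho}\frac{e^{\langle\rho s-s_0,T\rangle}}{d(\rho s-s_0)}\,(M(\rho,s)\phi,\varphi_\rho).$$
Here $\rho$ runs over the signed permutations of the $r$ blocks, $M(\rho,s)$ is the global intertwining operator, and $\varphi_\rho$ is the corresponding constant term of $\varphi$.

Put $s=s_0+\epsilon z$ with $z$ generic, multiply by $\prod_i\epsilon z_i$, and take the constant term in $\epsilon$. A term in which $\rho$ changes some sign gives a polynomial in $T$ times a decreasing exponential. If $\rho$ is a permutation, then $M(\rho,s_0)$ is unitary, and the pairing tends to $(\phi,\varphi_1)$ by the functional equation on $M$. Moreover
$$\sum_{\rho\in S_r}\frac1{d(\rho z)}=\frac1{z_1\cdots z_r}.$$
Letting $T\to\infty$ proves the first equality. The constant term of $\varphi$ along $P$ is the Eisenstein series on $M$ formed from $\varphi_1$. So the second equality is (a), integrated over $P(\A)\backslash G(\A)$.
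\end{proof}

\begin{lemma}\label{pseudo}
Let $\theta$ be a pseudo-Eisenstein series on $G$ with cuspidal datum $(P_1,\otimes_i\tau_i)$, formed from a section whose Mellin transform at $s_0$ is $\phi\in\mathcal I$. Then the orthogonal projection of $\theta$ to $\E_\tau$ is $\E\phi$. The period $\Per(\theta)$ depends only on $\phi$, and for factorizable $\phi$,
$$\Per(\theta)=2^{-r}\rprod_v\ell_v(W_{\phi,v}).$$
\end{lemma}

\begin{proof}
Unfolding gives $\langle\theta,\varphi\rangle=(\phi,\varphi_1)$ for $\varphi\in\E_\tau$. So the first assertion follows from Lemma \ref{inner}.

The series defining $\theta$ remains bounded when its terms are replaced by their absolute values. Hence $\Per(\theta)$ unfolds to a sum over $P_1(k)\backslash G(k)/H(k)$. We use the standard description of these double cosets, cf.\ [LR], and [MO2], [WX] for this pair. The image of a stabilizer in the Levi subgroup of $P_1$ either contains the unipotent radical of a proper parabolic subgroup, or is a product of factors of three kinds:
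\begin{itemize}
\item the group $\GL_{n_i}$ over $k$, in one block;
\item the group $\Sp_{n_i}$ over $K$, in one block;
\item a twisted diagonal in two blocks, whose period vanishes unless $\tau_j$ is a twist of $\tau_i$ or of $\bar\tau_i^\vee$ by a power of $\nu$.
\end{itemize}
A unipotent radical gives zero by cuspidality. A symplectic factor gives zero by [JR]. A diagonal gives zero because the $\tau_i$ are distinct and conjugate-selfdual.

There remains the closed orbit, consisting of the flags defined over $k$. Thus
$$\Per(\theta)=\int_{P_H(\A)\backslash H(\A)}\int_{\GL_n(k)\backslash\GL_n(\A)}\theta^M(m(a)h)\,|\det a|^{-n-1}\,da\,dh,$$
where $\theta^M$ is the sum of the section over $P_1(k)\backslash P(k)$. Since $|\det a|^{n+1}=\delta_P^{1/2}\nu^{1/2}(m(a))$, the formula follows from (b).
\end{proof}

\begin{theorem}\label{global}
The period $\Per$ converges absolutely on $\E_\tau$ and is nonzero there. If $\varphi\in\E_\tau$ is a nonzero factorizable vector and $W_\varphi=\prod_vW_v$, then
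$$\Per(\varphi)=\rprod_v\lambda_v(W_v),\qquad\frac{|\Per(\varphi)|^2}{\langle\varphi,\varphi\rangle}=\frac1{2^r}\ \rprod_v\frac{|\lambda_v(W_v)|^2}{[W_v,W_v]_v}.$$
Explicitly, for a sufficiently large finite set $S$ of places,
$$\frac{|\Per(\varphi)|^2}{\langle\varphi,\varphi\rangle}=\frac1{2^r}\cdot\frac{L^S(2,\tau,\As)}{L^S(1,\tau,\As\otimes\eta)}\cdot\prod_{i=1}^n\frac{L^S(2i-1,\eta)}{\zeta^S(2i)}\cdot\prod_{v\in S}\frac{|\lambda_v(W_v)|^2}{[W_v,W_v]_v}.$$
\end{theorem}

\begin{proof}
Fix $f\in C_c^\infty(G(\A))$, and let $R(f)$ denote right convolution. On a Siegel set we have the standard estimate $|R(f)\varphi|\ll\delta_B^{1/2}\|\varphi\|_2$ for $\varphi\in L^2([G])$. A Siegel set of $H$ lies in one of $G$. By \eqref{modulus}, $\delta_B^{1/2}\delta_{B_H}^{-1}=\prod|t_i|^{-1}$, which is integrable over the region $|t_1|\gg\dots\gg|t_n|\gg1$. Hence $\Per\circ R(f)$ is a bounded linear form on $L^2([G])$. In particular $\Per$ converges on square-integrable automorphic forms.

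Let $\Lambda$ be the continuous linear form on the smooth vectors of $\E_\tau$ given by $\prod^*_v\lambda_v(W_v)$, and let ${\rm pr}$ be the orthogonal projection to $\E_\tau$. Lemma \ref{pseudo}, Proposition \ref{transition} and Lemma \ref{coefficient} give
$$\Per(\theta)=2^{-r}\rprod_v\lambda_v(\M_vW_{\phi,v})=\Lambda(\E\phi)=\Lambda({\rm pr}\,\theta).$$
This holds for every ordering of the $\tau_i$. The corresponding pseudo-Eisenstein series span a space which is stable under $R(f)$ and whose closure in $L^2([G])$ contains $\E_\tau$. The bounded forms $\Per\circ R(f)$ and $\Lambda\circ R(f)\circ{\rm pr}$ agree on this space, hence on $\E_\tau$. As $f$ is arbitrary, $\Per=\Lambda$ on $\E_\tau$.

Write $\varphi=\E\phi$ with $\phi$ factorizable. By Lemma \ref{inner}, the definition of $[\,,]$ and Lemma \ref{coefficient},
$$\langle\varphi,\varphi\rangle=\rprod_v[\M_vW_{\phi,v},W_v]_v=2^r\rprod_v[W_v,W_v]_v.$$
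This proves the second formula. The explicit version follows from \eqref{unram} and Proposition \ref{transition}. Finally, $L^S(2,\tau,\As)\neq0$ and each $\lambda_v$ is nonzero on $\pi_{\tau_v}$, so $\Per\neq0$.
\end{proof}

\section{Interpretation via Langlands parameters}\label{sec:param}

We conclude by comparing the two theorems with [SV, \S\S16--17]. The dual group of $X$ is $\GL_n(\C)$, with the Galois action which defines the $L$-group of $\U_n$. It maps to $\GL_{2n}(\C)$ through the tensor product with the two-dimensional representation of Arthur's $\SL_2(\C)$.

Base change identifies the set of tempered $L$-packets $\sigma$ of the quasi-split group $\U_n(F)$ with $\T$. One takes stable base change if $n$ is odd and unstable base change if $n$ is even. Under this identification, the formula of [BP] is
\begin{equation}\label{density}
d\mu(\sigma)=c\,\frac{|\gamma^*(0,\sigma,\Ad,\psi)|}{|S_\sigma|}\,d\sigma.
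\end{equation}
Here $S_\sigma$ is the component group of the parameter, $\gamma^*$ is the regularized value of the adjoint $\gamma$-factor at $0$, and $d\sigma$ is the natural measure used in [BP], which is counting measure on discrete parameters. The constant $c>0$ only converts the Haar measures of [BP] into ours.

If $\tau$ has Langlands parameter $\rho$, then $\pi_\tau$ has parameter $\rho\nu^{1/2}\oplus\rho\nu^{-1/2}$. This is the Langlands parameter attached to the Arthur parameter $\rho\boxtimes\C^2$. So Theorem \ref{local} says that $L^2(X)$ is the transfer of the tempered spectrum of $\U_n$ along the map of dual groups, each $L$-packet contributing exactly one representation, with density \eqref{density}. By Corollary \ref{discrete}, the relative discrete series correspond to the discrete $L$-packets of $\U_n$, and their formal degrees are
$$c\,|\gamma(0,\sigma,\Ad,\psi)|/|S_\sigma|.$$

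Globally, $\tau_1\boxplus\dots\boxplus\tau_r$ corresponds in the same way to a generic discrete parameter $\sigma$ of $\U_n$, and every such parameter arises so. Its component group has order $2^r$, and $L(s,\tau,\As\otimes\eta)=L(s,\sigma,\Ad)$. Theorem \ref{global} therefore says that $|\Per|^2$ is $|S_\sigma|^{-1}$ times the Euler product of the local forms $|\lambda_v|^2$. At the places where $\tau_v$ is tempered and $K_v$ is a field, these are the forms in the Plancherel formula of Theorem \ref{local}, and at the remaining places they are given by the same integrals.

\end{document}
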